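# Parity and GR(1) Games in Near-Quadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve parity games with $n$ vertices and three or four priorities in deterministic time $O(n^2\log n)$. The best previous bounds in terms of $n$ were $O(n^{5/2})$ and $O(n^3)$. For every fixed number $c\ge3$ of priorities we obtain $O(n^2\log^{\lfloor (c-1)/2\rfloor}n)$, and the exponent $2$ is optimal. The same method improves the bound for GR(1) games from $O(k_1k_2n^{5/2})$ to $O(k_1k_2n^2\log n)$.

## 1. Introduction

Consider a parity game with $n$ vertices, $m$ edges and priorities $0,\dots,c-1$, where $c\le n$. Every vertex has a successor, so $n\le m\le n^2$. The case $c=3$ is equivalent to one-pair Streett games. We write $\lg=\log_2$, and $\tilde O$ hides polylogarithmic factors.

### Previous results

Jurdziński [11] solved the case $c=3$ in time $O(mn)$. Chatterjee and Henzinger [5] solved $c=2$ in time $O(n^2)$. Chatterjee, Henzinger and Loitzenbauer [6] refined Schewe's algorithm [15] for dense graphs. They obtained $O(n^{5/2})$, $O(n^3)$, $O(n^{10/3})$ and $O(n^{15/4})$ for $c=3,4,5,6$, and $n^{c/3+O(1)}$ in general.

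After the quasi-polynomial algorithm of Calude et al. [2], Jurdziński and Lazić [12] and Fearnley et al. [8] obtained $\tilde O(mn)$ for every fixed $c$. The bound of [12] for $c\le\lg n$ is $O(mn^{2.38})$.

Polynomial-time algorithms for unrestricted $c$ appeared in 2026. Following a result of OpenAI on mean-payoff games, the preprint [16] states the explicit bound $O(m+n^{159}(c+1)^4)$. This does not improve the bounds for few priorities.

For GR(1) games with $k_1$ assumptions and $k_2$ guarantees, the known bounds are $O(k_1k_2mn)$, by Juvekar and Piterman [14], and $O(k_1k_2n^{5/2})$, by Chatterjee, Dvořák, Henzinger and Loitzenbauer [3].

### New results

**Theorem 1.** Let $c\ge3$ and $h=\lfloor (c-1)/2\rfloor$. The winning sets of a parity game with $c$ priorities, and positional winning strategies for both players, can be computed deterministically in time
$$
O\!\left(n^2\,\lg\frac{2m}{n}\cdot\binom{\lfloor\lg n\rfloor+h+1}{h-1}\right).
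$$
The implied constant does not depend on $c$.

**Theorem 2.** The winning sets of a GR(1) game with $k_1\ge1$ assumptions and $k_2\ge1$ guarantees can be computed deterministically in time $O(k_1k_2\,n^2\lg(2m/n))$.

In terms of $n$, these compare with the best earlier bounds known to us as follows.

| Game | Previous bound | This paper |
|---|---|---|
| $c=3$ | $O(n^{5/2})$ [6] | $O(n^2\log n)$ |
| $c=4$ | $O(n^3)$ [6] | $O(n^2\log n)$ |
| fixed $c\ge5$ | $\tilde O(n^3)$ [8, 12] | $O(n^2\log^{\lfloor (c-1)/2\rfloor}n)$ |
| $c=o(\log n)$ | $n^{3+o(1)}$ [12] | $n^{2+o(1)}$ |
| $c\le\lg n$ | $O(n^{4.38})$ [12] | $O(n^{3.38})$ |
| GR(1) | $O(k_1k_2n^{5/2})$ [3] | $O(k_1k_2n^2\log n)$ |

The gain is not confined to very dense graphs. For $c=3$, our bound $O(n^2\lg(2m/n))$ is always $O(mn)$, and it is $o(mn)$ as soon as $m/n\to\infty$. Time $\Omega(n^2)$ is necessary on dense graphs (Section 8), so Theorem 1 determines the exponent of $n$ for every fixed $c\ge3$.

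We do not treat the other problem of [6], Streett objectives in one-player graphs, which has a randomized near-linear algorithm [4].

### Method and credit

A progress-measure algorithm [11] raises vertex labels until they satisfy a constraint along the edges. The factor $m$ in its running time comes from re-examining edges whenever a label changes.

We use the labels of Jurdziński and Lazić [12], which are the leaves of a tree (see also [9]). Their median-splitting construction places few vertices in each small subtree. We turn this property into an inference rule: if many neighbours of a vertex have reached a subtree, then the vertex can be moved past that subtree. This bounds the work per vertex and subtree independently of the degree. To make the rule apply to both players, we reverse the edges of the minimizing player.

Raising labels by counting nearby predecessors is inspired by the incremental topological ordering algorithm of Bender, Fineman, Gilbert and Tarjan [1]. Our outer loop searches for dominions of doubling size and charges the work to their attractors, following [5, 6, 15].

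## 2. Preliminaries

A *game graph* is a finite directed graph without parallel edges in which every vertex has a successor and belongs to one of two players, Even and Odd. Loops are allowed. The owner of the current vertex chooses the next edge. In a parity game each vertex $v$ has a priority $\alpha(v)$, and Even wins a play if the largest priority seen infinitely often is even. Each vertex is won by exactly one player, and each player has a positional strategy that wins on that player's whole winning set [7].

The *attractor* of a set $X$ for a player is the set of vertices from which that player can force a visit to $X$. A positional strategy suffices for this. The complement of the attractor induces a game graph that this player cannot leave. Given the out-degrees, the usual backward search computes an attractor in time $O(n)$ plus the total in-degree of its vertices.

Call a set $D$ *closed* if every Odd vertex of $D$ has all its successors in $D$ and every Even vertex of $D$ has a successor in $D$. Choosing one such successor for each Even vertex, and keeping all edges of Odd vertices, gives a *strategy graph* on $D$. A *dominion* is a closed set, possibly empty, that has a strategy graph in which the largest priority on every cycle is even. Even wins from every vertex of a dominion. Deleting the Even attractor of a dominion does not change the winner of any remaining vertex [13, Lemma 4.5].

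We write
$$
D^+=D\cup\{v: v\text{ belongs to Even and has a successor in }D\}.
$$
This set is contained in the Even attractor of $D$.

We use a RAM whose words can hold a memory address. In Theorem 1, $O(\log n)$ bits suffice whenever $c=O(\log n)$. We also use constant-time lowest common ancestor queries in a tree, after linear preprocessing [10].

Throughout, $n$ and $m$ refer to the input game, and
$$
L=\lfloor\lg n\rfloor+2,\qquad \Delta=\lg(2m/n),\qquad \beta=\binom{L+h-1}{h-1}.
$$
Thus $2n<2^L\le4n$ and $\Delta\ge1$. All priorities lie in $\{0,\dots,2h+1\}$, and the bound of Theorem 1 is $O(n^2\beta\Delta)$.

## 3. A fast solver for order constraints

A *capacitated tree* is a rooted ordered tree $T$ in which every node $I$ has at most three children and an integer capacity $\operatorname{cap}(I)\ge1$. Number its leaves $1,\dots,N$ from left to right and put $\top=N+1$. The numbers $1,\dots,N+1$ are the *labels*. The leaves below a node $I$ form an interval, so we may write $t\in I$, $\min I$ and $\max I$.

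A *system* over $T$ consists of:

- a set $Z$ of variables and a subset $M\subseteq Z$;
- a set $A$ of *arcs* $(a,b)$ between distinct variables;
- a set of *links* $(a,b,f)$, where $a\neq b$ are variables and $f$ is a nondecreasing map from labels to labels that can be evaluated in constant time.

Each variable is the source $a$ of at most two links. Let $d(b)$ be the number of arcs into $b$.

A *solution* is a map $\lambda$ from variables to labels such that:

- **(S1)** $\lambda(a)\le\lambda(b)$ for every arc $(a,b)$;
- **(S2)** every $a\in M$ with $\lambda(a)\ne\top$ has an arc $(a,b)$ with $\lambda(a)=\lambda(b)$;
- **(S3)** $f(\lambda(a))\le\lambda(b)$ for every link $(a,b,f)$.

A solution $\pi$ is *spread* if, for every node $I$ and every variable $b$ with $\pi(b)\in I$, at most $\operatorname{cap}(I)$ arcs $(a,b)$ have $\pi(a)\in I$.

**Proposition 3.** Suppose each variable $b$ is given with $d(b)$ and a list of its incoming arcs. In time
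$$
O\Big(\sum_{I\in T}\big(|Z|+\min\{|Z|\operatorname{cap}(I),\,|A|\}\big)\Big)\tag{1}
$$
one can compute a solution $\lambda$ such that $\lambda\le\pi$ pointwise for every spread solution $\pi$.

The computed solution need not be spread, and the algorithm need not read all arcs.

### The algorithm

We maintain labels $\lambda(z)$, which only increase, and counters $\operatorname{cnt}(b,I)$, which start at zero. Every arc $(a,b)$ is in one of four states, with the following invariants.

| State | Invariant |
|---|---|
| pending | none |
| tight | $\lambda(a)=\lambda(b)\ne\top$ |
| asleep at a node $J$ | $\lambda(a)\in J$ and $\lambda(b)>\max J$ |
| retired | $\lambda(b)=\top$ |

**Initialization.** If $d(b)$ exceeds the capacity of the root, set $\lambda(b)=\top$ and regard the arcs into $b$ as retired, without reading them. Otherwise set $\lambda(b)=1$ and make the arcs into $b$ pending.

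**Advance$(z)$.** Let $t=\lambda(z)$. Make every tight arc incident to $z$ pending. Do the same for every arc out of $z$ that is asleep at a node $J$ with $\max J=t$. Set $\lambda(z)=t+1$.

**Examine$(a,b)$**, for a pending arc:

1. While $\lambda(b)<\lambda(a)$, call Advance$(b)$.
2. If $\lambda(b)=\top$, retire the arc and return.
3. Let $I$ be the lowest common ancestor of the leaves $\lambda(a)$ and $\lambda(b)$. If these leaves are equal, so that $I$ is a leaf, make the arc tight. Otherwise put the arc to sleep at the child of $I$ that contains $\lambda(a)$.
4. Increase $\operatorname{cnt}(b,I)$ by one. We say that the arc is *charged to* $I$.
5. If $\operatorname{cnt}(b,I)>2\operatorname{cap}(I)$, call Advance$(b)$ until $\lambda(b)>\max I$.

**Main loop.** Apply the following rules in any order until none applies.

- **(R1)** If some arc is pending, examine it.
- **(R2)** If a link $(a,b,f)$ has $\lambda(b)<f(\lambda(a))$, call Advance$(b)$.
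- **(R3)** If $a\in M$, $\lambda(a)\ne\top$, and no arc out of $a$ is pending or tight, call Advance$(a)$.

Examine establishes the invariant of the state it assigns. Advance makes pending every arc whose invariant it would break. Hence the invariants always hold.

### Proof of Proposition 3

**(a) An arc is charged to a given node at most twice.** Suppose $(a,b)$ is charged to $I$.

If $I$ is a leaf, the arc becomes tight. It becomes pending again only when an endpoint leaves $I$, and that endpoint never returns.

If $I$ is internal, then $\lambda(a)$ lies in a child of $I$ other than the last. The arc sleeps until $\lambda(a)$ leaves that child. There are at most two such children.

**(b) The number of examinations is bounded by (1).** By (a), $\operatorname{cnt}(b,I)\le2d(b)$. Also $\operatorname{cnt}(b,I)\le2\operatorname{cap}(I)+1$, because at this value step 5 moves $\lambda(b)$ out of $I$ for good. Therefore
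$$
\sum_b\operatorname{cnt}(b,I)\le3\min\{|Z|\operatorname{cap}(I),\,|A|\}.
$$
Every examination either increases a counter or retires an arc. The number of arcs not retired at initialization is at most $\min\{|Z|\operatorname{cap}(\mathrm{root}),|A|\}$. This proves (b). Since (R2) and (R3) increase labels, the algorithm terminates.

**(c) The final labelling is a solution.** At termination no arc is pending, so the invariants give (S1). Since (R3) does not apply, every $a\in M$ with $\lambda(a)\ne\top$ has a tight outgoing arc, which gives (S2). Since (R2) does not apply, (S3) holds.

**(d) At all times $\lambda\le\pi$ for every spread solution $\pi$.** If $\pi(b)\ne\top$, then by (S1) all arcs $(a,b)$ have $\pi(a)\ne\top$. Since $\pi$ is spread, $d(b)\le\operatorname{cap}(\mathrm{root})$. So $\lambda\le\pi$ after initialization.

Assume inductively that $\lambda\le\pi$. We show that Advance$(z)$ is called only when $\lambda(z)<\pi(z)$. There are four cases.

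- In step 1, $\lambda(b)<\lambda(a)\le\pi(a)\le\pi(b)$.
- In (R2), $\lambda(b)<f(\lambda(a))\le f(\pi(a))\le\pi(b)$.
- In (R3), every arc $(a,b)$ is asleep or retired, so $\lambda(a)<\lambda(b)$ for all of them. If $\pi(a)=\top$, then $\lambda(a)<\pi(a)$. Otherwise (S2) gives an arc $(a,b)$ with $\pi(a)=\pi(b)\ge\lambda(b)>\lambda(a)$.
- In step 5, by (a), more than $\operatorname{cap}(I)$ distinct arcs $(a,b)$ have been charged to $I$. Each of them satisfies
$$\min I\le\lambda(a)\le\pi(a)\le\pi(b).$$
If $\pi(b)\le\max I$, then $\pi(b)$ and all these $\pi(a)$ lie in $I$, contradicting that $\pi$ is spread. So $\pi(b)>\max I$, which justifies every call in step 5.

**(e) The running time is (1).** Keep a queue of pending arcs. For each variable, keep a doubly linked list of its incident tight arcs and the number of its outgoing arcs that are pending or tight. For each pair of a variable and a node, keep the counter and a list of the outgoing arcs asleep at that node. Initializing these structures and the ancestor queries fits within (1).

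The nodes $J$ with $\max J=t$ are found by walking up from the leaf $t$, and each node occurs for exactly one $t$. So all calls to Advance take $O(|Z||T|)$ time in total, plus constant time for each arc made pending. The latter cost is paid by the next examination of that arc. Apart from its calls to Advance, an examination takes constant time.

Finally, keep a work list of candidates for (R2) and (R3). It initially holds all links and all of $M$. When a variable advances, add the at most two links of which it is the source. When the number of pending or tight arcs out of some $a\in M$ drops to zero, add $a$. No other event can make either rule applicable. Discard a candidate once its rule is found not to apply. This adds constant time per advance or examination, so (b) gives the bound (1). ∎

## 4. The label trees

For $\ell\ge1$ and $h\ge0$, define a capacitated tree $T(\ell,h)$ recursively. Its root has *type* $(\ell,h)$ and capacity $2^\ell$. If $h=0$, the root is a leaf. Otherwise its subtrees are, from left to right,
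$$
T(\ell-1,h),\qquad T(\ell,h-1),\qquad T(\ell-1,h),
$$
where the first and third are omitted if $\ell=1$.

For $0\le i\le h$, an *$i$-block* is a highest node whose type has second coordinate $i$. Every leaf $t$ lies in exactly one $i$-block, written $B_i(t)$. As intervals of leaves,
$$
\{t\}=B_0(t)\subseteq B_1(t)\subseteq\dots\subseteq B_h(t)=\{1,\dots,N\}.
$$
For each $i$ we order the $i$-blocks from left to right.

For $r=(r_{h-1},\dots,r_0)\in\mathbb N^h$, put $r|_i=(r_{h-1},\dots,r_i)$, so that $r|_h$ is empty. Tuples are compared lexicographically. The next lemma is the tree coding of [12], with the occupancy of every node recorded.

**Lemma 4.** Let $|S|<2^\ell$ and $r:S\to\mathbb N^h$. There is a map $\pi$ from $S$ to the leaves of $T(\ell,h)$ such that:

1. for all $z,z'\in S$ and $0\le i\le h$, we have $B_i(\pi(z))\le B_i(\pi(z'))$ if and only if $r(z)|_i\le r(z')|_i$;
2. for every node $I$, fewer than $\operatorname{cap}(I)$ elements $z\in S$ have $\pi(z)\in I$.

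*Proof.* Use induction on $\ell+h$. The cases $h=0$ and $S=\emptyset$ are trivial. Otherwise take a median of the first coordinates $r_{h-1}(z)$. Split $S$ into $S_<,S_=,S_>$ by comparing the first coordinate with this median. Then $|S_<|,|S_>|\le|S|/2<2^{\ell-1}$. In particular, both sets are empty if $\ell=1$.

By induction, map $S_<$ and $S_>$ into the left and right subtrees. Map $S_=$, with the first coordinate removed, into the middle subtree. Property 2 holds at the root by assumption and elsewhere by induction.

Property 1 is trivial for $i=h$. For $i<h$, the $i$-blocks of the tree are exactly those of its subtrees. So property 1 holds within each part by induction. For elements of different parts, both comparisons are decided by the order of the parts. ∎

**Lemma 5.** For $h\ge1$ and $1\le q\le\ell$, the tree $T(\ell,h)$ has at most $2^{\ell-q+1}\binom{\ell+h-1}{h-1}$ nodes of capacity $2^q$.

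*Proof.* An internal node of capacity $2^q$ is reached from the root by $\ell-q$ steps to an outer child and $s\le h-1$ steps to a middle child. The number of these nodes is
$$
2^{\ell-q}\sum_{s=0}^{h-1}\binom{\ell-q+s}{s}
=2^{\ell-q}\binom{\ell-q+h}{h-1}
\le2^{\ell-q}\binom{\ell+h-1}{h-1}.
$$
Every leaf is the middle child of an internal node of the same capacity, so the leaves at most double this count. ∎

To evaluate (1) we use the estimate
$$
\sum_{q\ge1}2^{-q}\big(n+\min\{n2^q,m\}\big)\le n\big(3+\lg(m/n)\big)\le3n\Delta.\tag{2}
$$
Indeed, $\min\{1,m/(n2^q)\}$ equals $1$ for $q\le\lg(m/n)$, and its remaining values sum to less than $2$.

## 5. Finding small dominions

### Edge constraints

The *edge constraints* of a game graph have two variables $x_v,y_v$ for each vertex $v$, and one arc for each edge $(v,w)$:

- the arc is $(x_w,y_v)$ if $v$ belongs to Odd;
- the arc is $(y_v,x_w)$ if $v$ belongs to Even.

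We set $M=\{y_v:v\text{ belongs to Even}\}$. Conditions (S1) and (S2) then have the following consequence.

> **(∗)** Suppose $\lambda(y_v)\ne\top$. Then $\lambda(x_w)\le\lambda(y_v)$ for every successor $w$ if $v$ belongs to Odd, and for some successor $w$ if $v$ belongs to Even.

To construct solutions, let $D$ be closed and let $r$ map $D$ to a linearly ordered set. Put
$$
S(D)=\{x_v:v\in D\}\cup\{y_v:v\in D^+\}.
$$
Extend $r$ to $S(D)$ by setting $r(x_v)=r(v)$ and
$$
r(y_v)=\begin{cases}
\max\{r(w):w\text{ is a successor of }v\}&\text{if }v\text{ belongs to Odd},\\
\min\{r(w):w\in D\text{ is a successor of }v\}&\text{if }v\text{ belongs to Even}.
\end{cases}
$$
This is well defined because $D$ is closed and every Odd vertex of $D^+$ lies in $D$.

**Lemma 6.** Let $\pi$ map $S(D)$ to leaves and all other variables to $\top$. Suppose that $r(z)\le r(z')$ implies $\pi(z)\le\pi(z')$ for all $z,z'\in S(D)$. Then $\pi$ satisfies (S1) and (S2).

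*Proof.* Consider an arc whose head lies in $S(D)$, as all other arcs satisfy (S1) trivially. If the arc is $(x_w,y_v)$, then $v\in D$ belongs to Odd, so $w\in D$ and $r(x_w)\le r(y_v)$. If it is $(y_v,x_w)$, then $w\in D$ and $v$ belongs to Even, so $v\in D^+$ and $r(y_v)\le r(x_w)$. This proves (S1).

For an Even vertex $v\in D^+$, a successor $w$ attaining the minimum has $r(y_v)=r(x_w)$. Hence $\pi(y_v)=\pi(x_w)$, which proves (S2). ∎

### Priority constraints

Let $H$ be a subgame of the input, and let $1\le\ell\le L$. For a leaf $t$ of $T(\ell,h)$ and $0\le i\le h$, define
$$
f_{2i}(t)=\min B_i(t),\qquad f_{2i+1}(t)=\max B_i(t)+1.
$$
Put $f_p(\top)=\top$ for all $p$. These maps are nondecreasing, and $f_{2h+1}$ is identically $\top$.

Form a system over $T(\ell,h)$ from the edge constraints of $H$ and the links $(y_v,x_v,f_{\alpha(v)})$. The procedure **Search$(H,\ell)$** applies Proposition 3 to this system and returns $\{v:\lambda(x_v)\ne\top\}$.

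Call a dominion *low* if it has no vertex of priority $2h+1$.

**Lemma 7.** Search$(H,\ell)$ returns a low dominion of $H$, together with a winning strategy on it. This dominion contains every low dominion $D$ of $H$ with $2|D^+|<2^\ell$. Given the lists of incoming arcs and their lengths, the running time is $O(2^\ell n\beta\Delta)$.

*Proof.* **The output is a low dominion.** Let $F$ be the output. For $v\in F$, (S3) gives $\lambda(y_v)\ne\top$ and $\alpha(v)\ne2h+1$. At each Even vertex $v\in F$, choose the edge given by a tight arc out of $y_v$. By (∗), $F$ is closed. By monotonicity and (S3), each edge $(v,w)$ of the resulting strategy graph satisfies
$$
\lambda(x_v)\ge f_{\alpha(v)}(\lambda(x_w)).
$$

Suppose a cycle of this graph has largest priority $2i+1$. For every $p\le2i+1$ and every leaf $t$ we have $f_p(t)\ge\min B_i(t)$. Hence $B_i(\lambda(x_v))\ge B_i(\lambda(x_w))$ along every edge $(v,w)$ of the cycle. The inequality is strict when $\alpha(v)=2i+1$, which is impossible on a cycle.

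**The output contains $D$.** Let $D$ be a low dominion with $2|D^+|<2^\ell$, and let $K$ be a strategy graph witnessing that it is a dominion. We construct a spread solution in which $x_v$ is not labelled $\top$ for any $v\in D$.

For $v\in D$ and $0\le i<h$, consider the finite walks in $K$ that start at $v$ and contain no priority above $2i+1$. Let $r_i(v)$ be the largest number of occurrences of priority $2i+1$ on such a walk, or $0$ if there is no such walk. This number is finite, since a repeated vertex of priority $2i+1$ would lie on a cycle with largest priority $2i+1$.

Let $(v,w)$ be an edge of $K$. Prepending $v$ to walks from $w$ shows that $r_i(v)\ge r_i(w)$ if $\alpha(v)\le2i+1$, with strict inequality if $\alpha(v)=2i+1$. Put $r=(r_{h-1},\dots,r_0)$. Since $D$ is low, it follows that for $i=\lfloor\alpha(v)/2\rfloor$,
$$
r(v)|_i\ge r(w)|_i,\quad\text{with strict inequality if }\alpha(v)\text{ is odd}.\tag{3}
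$$

Extend $r$ to $S(D)$, which has at most $2|D^+|<2^\ell$ elements. Define $\pi$ on $S(D)$ by Lemma 4, and set $\pi=\top$ elsewhere. Lemma 4(1) with $i=0$ and Lemma 6 give (S1) and (S2).

Condition (S3) is trivial for $v\notin D$. For $v\in D$, the definition of $r(y_v)$ gives an edge $(v,w)$ of $K$ with $r(w)\ge r(y_v)$. Put $i=\lfloor\alpha(v)/2\rfloor$. By (3) and Lemma 4(1),
$$
B_i(\pi(x_v))\ge B_i(\pi(y_v)),
$$
strictly if $\alpha(v)$ is odd. This says that $\pi(x_v)\ge f_{\alpha(v)}(\pi(y_v))$, so (S3) holds.

Distinct arcs into a variable have distinct tails, so $\pi$ is spread by Lemma 4(2). Proposition 3 now gives $\lambda(x_v)\le\pi(x_v)<\top$ for all $v\in D$.

**Running time.** Building $T=T(\ell,h)$ and tabulating all the maps $f_p$ takes time $O(h|T|)=O(n|T|)$. The system has at most $2n$ variables and $m$ arcs. By Proposition 3, Lemma 5 and (2), the total time is
$$
O\Big(\sum_{q=1}^{\ell}2^{\ell-q}\beta\,\big(n+\min\{n2^q,m\}\big)\Big)=O(2^\ell n\beta\Delta).\qquad∎
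$$

## 6. Proof of Theorem 1

Start with $H$ equal to the input game, and repeat the following round.

1. Run Search$(H,\ell)$ for $\ell=1,2,\dots,L$, stopping at the first nonempty output $F$.
2. If all outputs are empty, halt and assign the remaining vertices to Odd.
3. Otherwise assign the Even attractor of $F$ in $H$ to Even, and delete it from $H$.

**Correctness.** By Lemma 7 and Section 2, Even wins from every deleted vertex, and deletions do not change the winners of the other vertices.

Suppose Even wins from some vertex of the final game $H$. Consider the strategy graph of a positional winning strategy on her winning set, and let $D$ be a bottom strongly connected component of it. Then $D$ is a nonempty dominion. Each of its vertices lies on a cycle of the strategy graph, so none has priority $2h+1$. Since $2|D^+|\le2n<2^L$, Search$(H,L)$ would have returned a superset of $D$. This contradiction shows that Odd wins from all remaining vertices.

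**Running time.** The arcs into $x_v$ correspond to the edges entering $v$ from Even vertices. The arcs into $y_v$ correspond to the edges leaving $v$ if $v$ belongs to Odd, and there are none otherwise. With doubly linked lists, maintaining these lists, their lengths and the game graph under all deletions takes $O(m)$ time. All attractor computations together take $O(n^2+m)=O(n^2)$ time.

Consider a round that succeeds at level $\ell$ and deletes $k\ge1$ vertices. Its searches cost $O(2^\ell n\beta\Delta)$, since their bounds form a geometric series. We claim that $2^\ell\le4k$. This is clear for $\ell=1$. For $\ell>1$, the low dominion $F$ was not found at level $\ell-1$, so Lemma 7 gives
$$
2^{\ell-1}\le2|F^+|\le2k.
$$
The round therefore costs $O(kn\beta\Delta)$, and all successful rounds together cost $O(n^2\beta\Delta)$. The final round obeys the same bound because $2^L\le4n$.

**Even's strategy.** On each deleted set, Even uses the strategy returned by Search on $F$ and the attractor strategy elsewhere. A play can leave a deleted set only for a set deleted earlier. It therefore eventually stays in one of the dominions, and Even wins it.

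**Odd's strategy.** In the input game, Even cannot leave the final subgame $H$. Let $C$ be the Odd attractor in $H$ of the vertices of priority $2h+1$, and let $H'=H-C$. Odd has no edge from $H'$ to $C$, so every dominion of $H'$ is a dominion of $H$. Hence Odd wins from every vertex of $H'$.

Exchange the players in $H'$ and add one to all priorities. The new priorities are at most $2h+1$. One more run of the loop above, with the same $h$, gives a winning strategy for Even in this game. That is a positional winning strategy for Odd in $H'$.

On $C$, Odd uses the attractor strategy, and at vertices of priority $2h+1$ he makes any move within $H$. A play then either sees priority $2h+1$ infinitely often or eventually stays in $H'$. Odd wins in both cases. ∎

**The bounds in the table.** For fixed $h$ we have $\beta=O(\log^{h-1}n)$, and $\beta=1$ when $c\in\{3,4\}$. Put $b=h-1$. If $1\le b=o(L)$, then $\beta\le(e(1+L/b))^b=n^{o(1)}$. If $c\le\lg n$, then $b\le L/2$. The binomial theorem gives $\beta\,(2/3)^L(1/3)^b\le1$, so $\beta\le(3\sqrt3/2)^L=O(n^{1.378})$.

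## 7. Proof of Theorem 2

A GR(1) game has vertex sets $P_1,\dots,P_{k_1}$ and $Q_1,\dots,Q_{k_2}$. Even wins a play if some $P_i$ is visited only finitely often or every $Q_j$ is visited infinitely often. Indices $j$ are taken modulo $k_2$. We express ranks of the kind used in [14] as a system.

**The system.** In $T(L,1)$, replace each leaf $t$ by a binary tree with $2k_1-1$ nodes and leaves $(t,1),\dots,(t,k_1)$. All new nodes inherit the capacity of $t$.

Take $k_2$ disjoint copies of the edge constraints, with variables $x_{v,j},y_{v,j}$. For each $v$ and $j$, add one link.

- If $v\in Q_j$, add $(y_{v,j+1},x_{v,j},g)$. Here $g(\top)=\top$, and $g$ sends every leaf to the first leaf.
- If $v\notin Q_j$, add $(y_{v,j},x_{v,j},g_v)$. Here $g_v(s)=s+1$ if $s$ is a leaf $(t,i)$ with $v\in P_i$, and $g_v(s)=s$ otherwise.

The map $g_v$ is nondecreasing because $s\le g_v(s)\le s+1$. It can be evaluated in constant time from a membership table. Each variable is the source of at most two links.

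Apply Proposition 3 and return $\{v:\lambda(x_{v,1})\ne\top\}$ as Even's winning set. There are $2k_2n$ variables, $k_2m$ arcs, and $O(k_12^{L-q})$ nodes of capacity $2^q$. By (1) and (2), the time is $O(k_1k_2n^2\Delta)$.

**Even wins from every returned vertex.** She keeps an index $j$, initially $1$, and maintains $\lambda(x_{v,j})\ne\top$ at the current vertex $v$. She sets $j'=j+1$ if $v\in Q_j$, and $j'=j$ otherwise. By (S3), $\lambda(y_{v,j'})\ne\top$. By (∗), she can ensure that the next vertex $w$ has $\lambda(x_{w,j'})\le\lambda(y_{v,j'})$. She then continues with index $j'$.

If the case $v\in Q_j$ occurs infinitely often, every $Q_j$ is visited infinitely often. Otherwise $j$ is eventually fixed, and all later moves $(v,w)$ satisfy
$$
\lambda(x_{v,j})\ge g_v(\lambda(y_{v,j}))\ge\lambda(y_{v,j})\ge\lambda(x_{w,j}).
$$
These labels eventually all equal one leaf $(t,i)$. From then on $g_v$ fixes this leaf, so the play avoids $P_i$. Even wins in both cases.

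**Every vertex won by Even is returned.** Let $W$ be her winning set. The objective does not depend on finite prefixes, so $W$ is closed, $W^+=W$, and a winning strategy never leaves $W$. For a set $Y$, let $\operatorname{Pre}(Y)$ consist of the Even vertices with a successor in $Y$ and the Odd vertices with all successors in $Y$.

Fix $j$. We partition $W$ into sets $X_0,X_1,\dots$ with associated indices $i_0,i_1,\dots$. We start with $X_0=W\cap Q_j$, which may be empty, and $i_0=1$. For $q\ge1$, every $v\in X_q$ will satisfy
$$
v\in\operatorname{Pre}(X_{<q})\qquad\text{or}\qquad v\in\operatorname{Pre}(X_{\le q})\setminus P_{i_q},\tag{4}
$$
where $X_{<q}$ and $X_{\le q}$ denote the corresponding unions.

Suppose $R=W\setminus X_{<q}$ is nonempty. If $R$ meets $\operatorname{Pre}(X_{<q})$, let $X_q$ be the intersection and let $i_q=1$.

Otherwise $R$ induces a game graph, and Even can leave $R$ only by leaving $W$. In this induced graph, let $C_i$ be the Odd attractor of $P_i\cap R$. Suppose $C_i=R$ for all $i$. Then, against any strategy that stays in $W$, Odd can visit $P_1,\dots,P_{k_1}$ cyclically while staying in $R$. Since $R\cap Q_j=\emptyset$, this contradicts $R\subseteq W$. So we can choose $i_q$ such that $X_q=R\setminus C_{i_q}$ is nonempty. This set avoids $P_{i_q}$ and is closed in the induced graph, so it satisfies the second alternative of (4).

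Put $r(v)=q$ for $v\in X_q$, and extend $r$ to the set $S(W)$ in copy $j$. Since $|S(W)|\le2n<2^L$, Lemma 4 gives a map $\pi_0$ from $S(W)$ to the leaves of $T(L,1)$. Set
$$
\pi(z)=(\pi_0(z),\,i_{r(z)})\quad\text{for }z\in S(W),
$$
and set $\pi=\top$ on the other variables of copy $j$. For $z,z'\in S(W)$ we then have $\pi(z)\le\pi(z')$ exactly when $r(z)\le r(z')$. Do this for every $j$.

Lemma 6 gives (S1) and (S2). Condition (S3) is trivial for $v\notin W$. For $v\in W\cap Q_j$ it holds because $\pi(y_{v,j+1})\ne\top$. For $v\in X_q$ with $q\ge1$, condition (4) leaves two cases.

- If $r(y_{v,j})<q$, then $\pi(x_{v,j})\ge\pi(y_{v,j})+1\ge g_v(\pi(y_{v,j}))$.
- If $r(y_{v,j})=q$ and $v\notin P_{i_q}$, then $\pi(x_{v,j})=\pi(y_{v,j})=g_v(\pi(y_{v,j}))$.

So $\pi$ is a solution. Arcs stay within a copy, so $\pi$ is spread by Lemma 4(2). Hence $\lambda(x_{v,1})\le\pi(x_{v,1})<\top$ for every $v\in W$. The output is therefore exactly $W$, and by determinacy Odd wins from its complement. ∎

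## 8. Consequences and optimality

**Corollary 8.** For every fixed $\omega$-regular objective over a finite set of vertex colours, games with $n$ vertices can be solved in time $\tilde O(n^2)$. This includes Streett and Rabin games with any fixed number of pairs.

*Proof.* The objective is recognized by a fixed deterministic parity automaton. Its product with the game is a parity game with $O(n)$ vertices and $O(1)$ priorities. Apply Theorem 1. ∎

**The exponent 2 is optimal.** Let the input be given by successor lists. Take Odd vertices $u_1,\dots,u_s$, vertices $a_1,\dots,a_s$ of priority $0$, and vertices $b_1,\dots,b_s$ of priority $1$. Each $a_j$ and $b_j$ has only a loop. The $j$-th edge of $u_i$ goes to either $a_j$ or $b_j$. If all these edges go to the vertices $a_j$, Even wins from every $u_i$. Changing any one of the $s^2$ edges changes the answer, so a correct algorithm must read all of them. Since $n=3s$, this takes time $\Omega(n^2)$.

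For three and four priorities, Theorem 1 is thus optimal on dense graphs up to one factor of $\log n$. We do not know whether that factor can be removed.
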